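# Even Maass cusp forms and spectral simplicity for almost all Hecke triangle groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** The non-arithmetic Hecke triangle groups $\Gamma_q$ are conjectured to have no even Maass cusp forms. We prove that at most $(T\log Q)^C$ of the groups with $q\le Q$ have an even Maass cusp form with eigenvalue at most $T$, and that at most $T^C$ groups altogether have a multiple odd eigenvalue in this range. Hence, for almost all $q$, the cuspidal spectrum of $\Gamma_q$ up to $q^\delta$ is simple and purely odd. No hypothesis on multiplicities is needed. The proof rests on a Jensen inequality on the complex spectral curve of the family.

## 1. Introduction

How much of the Laplace spectrum of a non-compact hyperbolic surface of finite area is discrete? Selberg showed that for congruence groups the Maass cusp forms obey Weyl's law. Phillips and Sarnak [PS1] discovered that these embedded eigenvalues are unstable. Since then one expects cusp forms to be abundant only where arithmetic or symmetry forces them to be.

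The standard test case is the family of Hecke triangle groups
$$\Gamma_q=\big\langle z\mapsto -1/z,\ z\mapsto z+2\cos(\pi/q)\big\rangle,\qquad q=3,4,5,\dots$$
The reflection $z\mapsto-\bar z$ provides each of them with infinitely many odd cusp forms. The Phillips–Sarnak conjecture for this family says that even cusp forms exist only for the arithmetic groups $\Gamma_3,\Gamma_4,\Gamma_6$. The question is raised in [PS2], and numerical evidence is due to Winkler [Wi] and Hejhal [He]. Möller and Pohl [MP, Po1] translated it into a statement on transfer operators. Pohl [Po2], whose article is our starting point, was led by it to ask how these operators behave along sequences of Hecke triangle groups.

The known evidence from deformation theory concerns generic members of continuous families. The theorems of Wolpert [Wo], Judge [Ju] and Luo [Lu] depend on unproved hypotheses on multiplicities. Hillairet and Judge [HJ] let $q$ be a real parameter and proved unconditionally that the underlying triangle has no even cusp forms unless $q$ lies in a countable set. As they point out, this does not answer the question for the groups. Each $\Gamma_q$ is rigid, and the countable set might contain every integer.

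In this article we obtain results for the groups themselves. We show that there is an absolute constant $C$ such that, for all $T\ge2$ and $Q\ge3$,
$$\#\{q\le Q \mid \Gamma_q \text{ has an even cusp form with eigenvalue}\le T\}\le (T\log Q)^C,$$
$$\#\{q \mid \Gamma_q \text{ has a multiple odd eigenvalue}\le T\}\le T^C$$
(Theorem 6.1). Thus there is $\delta>0$ such that, for a set of integers $q$ of density one, **every Maass cusp form for $\Gamma_q$ with eigenvalue at most $q^\delta$ is odd, and its eigenvalue is simple.** Both bounds hold even if all real $q\ge3$ are counted. The first one therefore also gives a quantitative form, with an independent proof, of the countability theorem of [HJ] for these parameters. We do not prove the full conjecture for any single $q$: eigenvalues beyond a power of $q$ remain out of reach.

The main tool is a Jensen inequality for holomorphic operator families (Section 3). It transports a quantitative absence of cusp forms from one region of complex parameters to another, regardless of multiplicities. We apply it three times.

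We start at very thin triangles with a slightly non-real parameter, where cusp forms can be excluded directly. This yields bounds that are polynomial in $T$ and $Q$ (Section 4). The degeneration to thin triangles and the rescaling of their eigenvalues are taken from [HJ]. Passing to complex parameters replaces the analysis of eigenvalue crossings carried out there.

We then continue the eigenvalue problem to a sector of opening $3\pi/2$ in the $q$-plane. As in the uniqueness theorems of Carlson and Watson, an opening larger than $\pi$ is decisive: it makes the bound sublinear in $Q$ (Section 5). Finally, an interpolation argument turns the sublinear bound into a logarithmic one (Section 6). Section 7 records the consequences for transfer operators and Selberg zeta functions.

## 2. Preliminaries

The letters $C,c$ denote positive absolute constants which may change from line to line. Implied constants are absolute unless indicated otherwise. Throughout, $T\ge2$ and $Q\ge3$.

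### 2.1. Hecke triangles

For real $q\ge3$ put $\theta=\pi/q$, $t=\cos\theta$ and
$$\mathcal T_q=\{x+iy\in\mathbb H\mid 0<x<t,\ x^2+y^2>1\}.$$
This triangle has angles $\pi/2,\theta,0$. For integral $q$ it is half of a fundamental domain for $\Gamma_q$. The even, respectively odd, $L^2$-eigenfunctions of $\Delta=-y^2(\partial_x^2+\partial_y^2)$ on $\Gamma_q\backslash\mathbb H$ are then the Neumann, respectively Dirichlet, eigenfunctions on $\mathcal T_q$ [Ve].

### 2.2. Cusp forms and exceptional parameters

We treat both boundary conditions in parallel.

- In the *even case* (Neumann) let $j=0$, $e_0=1$ and $e_k(\xi)=\sqrt2\cos\pi k\xi$ for $k\ge1$.
- In the *odd case* (Dirichlet) let $j=1$ and $e_k(\xi)=\sqrt2\sin\pi k\xi$ for $k\ge1$.

For $y>1$ an eigenfunction has an expansion $\sum_{k\ge j}u_k(y)e_k(x/t)$. We call $q$ *$T$-exceptional* if there is a non-zero $L^2$-eigenfunction with eigenvalue at most $T$ and $u_j\equiv0$. Let $\mathcal E^+(T,Q)$ and $\mathcal E^-(T,Q)$ be the sets of real $T$-exceptional $q\in[3,Q]$ in the even and odd case. We omit the sign in statements valid for both.

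Thus $\mathcal E^+$ consists of the parameters with an even cusp form. The set $\mathcal E^-$ consists of those with an odd cusp form whose first Fourier coefficient vanishes. Since $u_1$ is a multiple of a fixed $K$-Bessel function, $\mathcal E^-$ contains all parameters with a multiple odd eigenvalue at most $T$.

### 2.3. The truncated Laplacian

We parametrize the triangle by $(\xi,\eta)\in(0,1)\times(0,\infty)$ via
$$x=t\xi,\qquad y^2=(1+t\eta)^2-t^2\xi^2(1-\eta)_+ .$$
Put $m=1+t\eta+\frac12t\xi^2\,1_{\eta<1}$ and $Z=\partial_\xi+m^{-1}t\xi(1-\eta)_+\partial_\eta$. The Dirichlet form and the $L^2$-product become $a$ and $t^2b$, where
$$a(u,w)=\iint\Big(\frac my\,Zu\,Z\bar w+\frac ym\,u_\eta\bar w_\eta\Big)d\xi\,d\eta,\qquad b(u,w)=\iint\frac m{y^3}\,u\bar w\,d\xi\,d\eta. \tag{2.1}$$
Outside the unit square $\square=(0,1)^2$, the form $a$ is Euclidean and $b$ has the weight $(1+t\eta)^{-2}$.

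We use a variant of the truncation of Lax–Phillips [LP] and Colin de Verdière [CV]. Let $\mathcal H$ be the space of functions $u=\sum_{k\ge j}u_k(\eta)e_k(\xi)$ with $u_j=0$ on $(2,\infty)$ and
$$\|u\|^2=\sum_k\int\big(|u_k'|^2+(1+\pi^2k^2)|u_k|^2\big)d\eta<\infty .$$
Here and in (2.1), the coefficient $u_j$ is only integrated over $(0,2)$, so it may jump at $2$. In the odd case we require $u_k(0)=0$ for all $k$. We distinguish the bounded functional
$$Lu=u_j(2^-).$$
If $q$ is $T$-exceptional, then for some $\lambda\in[0,T]$ the form $a-\lambda t^2b$ has a null vector $u\ne0$ with $Lu=0$.

### 2.4. Defects and Schur complements

We identify bounded sesquilinear forms with operators. For an operator $P$ on a Hilbert space with a distinguished functional $L$ let
$$\kappa(P)=\inf_{\|u\|=1}\big(\|Pu\|^2+|Lu|^2\big)^{1/2}.$$
If the norm is changed by a factor of at most $B$, then the value of $\kappa$ for a given form changes by a factor of at most $B^2$.

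Let $\kappa_q(\lambda)=\kappa(a-\lambda t^2b)$, computed with the inner product $a+t^2b$. The associated norm agrees with $\|\cdot\|$ up to a factor $q^C$. We define the *defect*
$$\mathcal D(q,T)=\sup_{\lambda\in\mathbb C,\ |\lambda|\le T}\log^+\frac1{\kappa_q(\lambda)} .$$
It is infinite if $q$ is $T$-exceptional.

With respect to this inner product, $a-\lambda t^2b$ is the operator $1-(\lambda+1)K$, where $0\le K\le1$. The operator $K$ is compact (see the last paragraph of the proof of Lemma 4.1). We write its eigenvalues as $1/(\lambda_n+1)$. Maxima over the empty set are understood to be $0$.

**Lemma 2.1.** *We have $\mathcal D(q,T)\le\log(4T)+\max_{\lambda_n\le3T}\log^+(1/\kappa_q(\lambda_n))$.*

*Proof.* Let $|\lambda|\le T$ and $\kappa=\kappa_q(\lambda)\le\frac12$. By the spectral theorem, $|\lambda_n-\lambda|\le\kappa(\lambda_n+1)$ for some $n$. Hence $\lambda_n+1\le2(T+1)$. As $\kappa_q$ is $1$-Lipschitz, $\kappa_q(\lambda_n)\le(2T+3)\kappa\le4T\kappa$. ∎

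Let $P$ act on an orthogonal sum $\mathcal H_0\oplus\mathcal H_1$, and let $\Pi$ be the projection onto $\mathcal H_1$. Suppose that the compression $P_1=\Pi P|_{\mathcal H_1}$ is invertible. On $\mathcal H_0$ we set $J=1-P_1^{-1}\Pi P$. The *Schur complement* $P^\flat=PJ$ acts on $\mathcal H_0$, which we endow with the functional $LJ$. It is injective if and only if $P$ is.

**Lemma 2.2.** *If $B\ge2$ and $\|P\|,\|L\|,\|P_1^{-1}\|\le B$, then $\|(P^\flat,LJ)\|\le3B^3$ and*
$$\kappa(P)\le\kappa(P^\flat)\le7B^4\kappa(P).$$

*Proof.* The norm bound and the first inequality follow from $\|u_0\|\le\|Ju_0\|\le2B^2\|u_0\|$. Given $u$, let $s=\|(Pu,Lu)\|$ and write $u=Ju_0+u_1$ with $u_i\in\mathcal H_i$. Then $P_1u_1=\Pi Pu$, so $\|u_1\|\le Bs$. It follows that $\kappa(P^\flat)\|u_0\|\le2B^2s$. Therefore $\kappa(P^\flat)\|u\|\le4B^4s+3B^4s$. ∎

## 3. Spectral curves and a Jensen inequality

Let $0<\varepsilon\le\frac12$, let $\ell,G\ge1$ and $B,R\ge2$, and put
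$$\Omega=\{z\in\mathbb C\mid -1<\operatorname{Re}z<\ell+2,\ |\operatorname{Im}z|<\pi/2\}.$$
Let $P(\mu,z)$, for $|\mu|<2R$ and $z\in\Omega$, be a holomorphic family of bounded operators on a Hilbert space with a distinguished functional $L$. We call $\mu$ an *eigenvalue at $z$* if $P(\mu,z)$ is not injective. We consider three conditions.

**(H1)** The norms of $P(\mu,z)$, $P(0,z)^{-1}$ and $L$ are at most $B$. There is a fixed closed subspace of codimension at most $B$ on which the compression of each $P(\mu,z)$ has an inverse of norm at most $B$.

**(H2)** Each eigenvalue $\mu$ at $z$ satisfies $|\arg\mu|\le\pi/4$. Moreover, $\pm\arg\mu\ge-\varepsilon$ whenever $\pm\operatorname{Im}z\ge0$.

**(H3)** There are $\phi\in[-1,1]$ and a measurable set $I\subseteq[0,1]+i\phi$ of length at least $\frac12$ such that $\kappa(P(\mu,z))\ge e^{-G}$ for all $z\in I$ and all eigenvalues $\mu$ at $z$ with $|\mu|\le R$.

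Condition (H2) is a complex form of the statement that eigenvalues almost increase with $z$. It prevents them from escaping to infinity on the way to $I$.

**Proposition 3.1.** *Assume (H1)–(H3). Let $R'=c\,\varepsilon e^{-\varepsilon\ell}R$ with a sufficiently small absolute constant $c$. Let $d(z)$ be the maximum of $\log^+(1/\kappa(P(\mu,z)))$ over the eigenvalues $\mu$ at $z$ with $|\mu|\le R'$. Then*
$$\#\{z\in[0,\ell+1]\mid d(z)=\infty\}+\int_0^{\ell+1}d(z)\,dz\ll e^\ell B^3G .$$

*Proof.* We start with the spectral curve. The Schur complement $P^\flat$ for the subspace in (H1) is a holomorphic $n\times n$ matrix with $n\le B$. We may assume $n\ge1$. The eigenvalues are the zeros of its determinant, which is bounded by $(3B^3)^n$. Since $P^\flat(0,z)^{-1}$ is a compression of $P(0,z)^{-1}$, we have $|\det P^\flat(0,z)|\ge B^{-n}$. By Jensen's formula, each $z$ has $O(B\log B)$ eigenvalues with $|\mu|\le R$.

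Let $\mathcal C$ be the normalization of the curve $\{\det P^\flat=0\}$. It is a possibly disconnected Riemann surface which maps properly to $\{|\mu|<2R\}\times\Omega$. The function $z$ is non-constant on each component, so no component is compact.

Let $F$ be the vector of maximal minors of the $(n+1)\times n$ matrix $(7B^4)^{-1}(P^\flat,LJ)$. It is holomorphic, and $\|F\|$ is the product of the singular values of that matrix. Lemma 2.2 gives
$$\big(\kappa(P)/7B^4\big)^n\le\|F\|\le\min\big(\kappa(P),\tfrac12\big). \tag{3.1}$$

Next we construct a test function on $\mathcal C$. Let $\nu_0$ and $\nu_1$ be arc length on $I$ and on $[0,\ell+1]$. Let $g_0,g_1$ be their Green potentials in $\Omega$, so that $-\nabla^2g_i=\nu_i$. They are continuous and vanish on $\partial\Omega$. The Green function of $\Omega$ is bounded by that of the full strip, which is
$$\frac1{2\pi}\log\left|\frac{e^z+e^{\bar z'}}{e^z-e^{z'}}\right| .$$
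Hence $g_0\ll e^{-\operatorname{Re}z}$ and $g_1\ll1$.

Comparison with the rectangle for $\ell=1$ gives $g_0\gg\cos\operatorname{Im}z$ for $0\le\operatorname{Re}z\le2$. For $\operatorname{Re}z\ge2$ the maximum principle then gives $g_0\gg\operatorname{Re}\sinh(\ell+2-z)/\sinh\ell$. Thus, for a small absolute $c_1>0$, the function $g=g_0-c_1e^{-\ell}g_1$ satisfies
$$g(z)\gg e^{-z}\qquad(0\le z\le\ell+1).$$

By (H2), the argument of $e^{-(1-\varepsilon)z}\mu$ has modulus at most $(\pi-\varepsilon)/2$ on $\mathcal C$. Hence
$$H=\frac{C}{\varepsilon R}\operatorname{Re}\big(e^{-(1-\varepsilon)z}\mu\big)$$
is a positive harmonic function on $\mathcal C$. For $C$ large we have $H\ge g_0$ wherever $|\mu|\ge R$. For $c$ small, on the set
$$\mathcal S=\{0\le z\le\ell+1,\ |\mu|\le R'\}\subseteq\mathcal C$$
we have $g-H\ge3\gamma$ with a constant $\gamma\asymp e^{-\ell}$. Choose a smooth convex function $\Theta$ with $\Theta(x)=0$ for $x\le\gamma$ and $\Theta(x)=x-2\gamma$ for $x\ge3\gamma$. Then $\Phi=\Theta(g-H)$ is supported in the compact set $\{g_0\ge\gamma,\ |\mu|\le R\}$. On $\mathcal S$ we have $\Phi\ge\gamma$ and $\Theta'(g-H)=1$.

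We pull $\nu_0,\nu_1$ back to $\mathcal C$ by summing over the fibers of $z$. Convexity, after mollification in local charts, yields the distributional inequality
$$\nabla^2\Phi\ge\Theta'(g-H)\,\big(c_1e^{-\ell}\nu_1-\nu_0\big). \tag{3.2}$$
Suppose that $F$ vanishes identically on a component. By (H3) and (3.1), this component has no point with $z\in I$ and $|\mu|\le R$. So $\Phi$ is subharmonic on it with compact support, and hence zero. Consequently all zeros of $F$ in $\mathcal S$ are isolated in $\mathcal C$.

For $0<\delta<\frac12$ the function $v_\delta=-\frac12\log(\|F\|^2+\delta)$ is smooth, positive and superharmonic. Pairing it with (3.2) gives
$$\int_{\mathcal C}\Phi\,(-\nabla^2v_\delta)+c_1e^{-\ell}\int_{\mathcal S}v_\delta\,d\nu_1\le\int_{|\mu|\le R}v_\delta\,d\nu_0\ll B\log B\cdot B(G+\log B)\ll B^3G .$$
Now let $\delta\to0$. Each zero of $F$ in $\mathcal S$ contributes at least $2\pi\gamma$ to the first integral. By (3.1), the limit of the second integral is at least $\int_0^{\ell+1} d(z)\,dz$. ∎

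## 4. The thin triangles and a polynomial bound

### 4.1. Complex parameters

We put $t=e^\tau/(1+e^\tau)$ and consider the forms (2.1) on $(\mathcal H,\|\cdot\|)$ for complex $\tau$. The rescaled eigenvalue is $E=t^2\lambda$. For real $q\ge3$ we have $e^\tau\asymp q^2$ and $d\tau\asymp dq/q$.

**Lemma 4.1.** *There are absolute constants $A,\phi_0>0$ such that $a$ and $b$ are holomorphic for $|\operatorname{Im}\tau|<\phi_0$ and have the following properties. Put $\mu=(E+1)(1+e^\tau)^A$.*

1. *If $a-Eb$ is not injective, then $E=0$ or $|\arg E|\ll|\operatorname{Im}\tau|$. Moreover, $|\arg\mu|\le\pi/4$, and $\pm\arg\mu\ge0$ whenever $\pm\operatorname{Im}\tau\ge0$.*
2. *For $|\mu|<2R$ and $e^{|\operatorname{Re}\tau|}\le B_0$, the family $a-Eb$ satisfies (H1) with $B=(RB_0)^C$.*

*Proof.* By symmetry we may assume $\phi=\operatorname{Im}\tau\ge0$. We mark the values at $\operatorname{Re}\tau$ by a subscript $0$. Then $|t-t_0|\ll\phi\,t_0(1-t_0)$. On $\square$ we have $1-t_0\le y_0^2\le4$ and $m_0\asymp1$. Hence $y/y_0$ and $m/m_0$ are $1+O(t_0\phi)$ there, and the coefficient of $\partial_\eta$ in $Z$ changes by $O(t_0\phi\,y_0)$. This shows holomorphy and
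$$a(u,u)=(1+O(t_0\phi))\,a_0(u,u).$$

The weight of $b$ has argument $O(t_0\phi)$ on $\square$. Elsewhere its argument lies in $[-2\phi,0]$, because $0\le\arg t\le\phi$. So for a null vector $u$, both $E=a(u,u)/b(u,u)$ and $E+1$ lie in the cone $-Ct_0\phi\le\arg\le C\phi$. Since $\arg(1+e^\tau)\asymp t_0\phi$, part 1 follows if we choose first $A$ large and then $\phi_0$ small.

For part 2, note that $|E+1|\le|\mu|$. The forms have norm $O(B_0^C)$, and
$$\operatorname{Re}(a+b)(u,u)\gg B_0^{-C}\|u\|^2,\qquad |b(u,u)|\ll B_0^C\iint\frac{|u|^2}{(1+\eta)^2}.$$
For $M\in\mathbb N$, divide $\{\eta<M\}$ into $M^3$ squares of side $1/M$. If $u$ has mean zero on each of them, the last integral is $O(M^{-2}\|u\|^2)$ by Poincaré's inequality. For $M$ a suitable power of $RB_0$, the form $a-Eb$ is therefore coercive on this subspace, with constant $\gg B_0^{-C}$. ∎

### 4.2. Resonant modes

In Sections 4.2 and 4.3 we fix a large absolute constant $A_1$, let $N$ be sufficiently large, and assume
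$$h:=|t|\asymp N^{-A_1},\qquad\operatorname{Im}\tau=-N^{-2},\qquad|E|\le N. \tag{4.1}$$
We write $X\lesssim Y$ if $X\le N^CY$ with $C$ independent of $A_1$. Let
$$V_k(\eta)=\pi^2k^2-E(1+t\eta)^{-2}.$$
For $k\ge1$, the $H^1$-solutions of $\psi''=V_k\psi$ on $(0,\infty)$ are the multiples of
$$(1+t\eta)^{1/2}K_\nu\big(\pi k(1+t\eta)/t\big),\qquad\nu^2=\tfrac14-E/t^2 .$$
Let $\psi_k$ be such a multiple with $|\psi_k(0)|^2+|\psi_k'(0)|^2=1$. Put $\delta_k=|\psi_k'(0)|$ in the even case and $\delta_k=|\psi_k(0)|$ in the odd case. We call $k$ *resonant* if $\delta_k\le h^{9/10}$.

The next lemma is the reason for leaving the real axis. Its proof is a quantitative version of Hille's Green transform argument for complex zeros [Hi].

**Lemma 4.2.** *At most one $k$ with $1\le k\le\sqrt N$ is resonant.*

*Proof.* For real $s$, the function $w(s)=K_\nu(\pi e^{hs}/t)$ satisfies
$$w''=Uw,\qquad U(s)=h^2(\pi^2t^{-2}e^{2hs}+\nu^2).$$
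Let $s_k=h^{-1}\log k$ and $n_k^2=|w(s_k)|^2+|w'(s_k)|^2$. The Cauchy data of $\psi_k$ at $0$ are proportional to the value of $(w,\frac thw'+\frac t2w)$ at $s_k$. So if $k$ is resonant, then $w'(s_k)$ in the even case, and $w(s_k)$ in the odd case, is $O(h^{9/10}n_k)$.

Let $H=h^{-1/4}$. We claim that every resonant $k\le\sqrt N$ satisfies
$$\int_0^Hs\,|w(s_k\pm s)|^2\,ds\gg H^2n_k^2/N. \tag{4.2}$$
Write $U(s_k)=\omega^2$ with $\operatorname{Re}\omega\ge0$, and put $\beta=|\omega|+1/H$. Then $\beta\ll\sqrt N$. Let $f(s)=e^{-\omega s}$ if $|\omega|H\ge1$, and $f(s)=\cosh\omega s+\sinh(\omega s)/(\omega H)$ otherwise. Then $f(0)=1$ and $|f'(0)|\asymp\beta$. On $[0,H]$ we have $|f|\ll1$ and $|f'|\ll\beta$.

Put $\zeta(s)=f(s)\chi(s/H)$, where $\chi$ is a fixed smooth function which equals $1$ on $[0,\frac12]$ and vanishes near $1$. Within distance $H$ of $s_k$ we have $|U'|\ll hN\le H^{-3}$. Hence
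$$|\zeta''(s)-U(s_k\pm s)\zeta(s)|\ll\beta s/H^2 .$$
Integration by parts gives
$$|\pm w'(s_k)-f'(0)w(s_k)|\ll\frac\beta{H^2}\int_0^Hs\,|w(s_k\pm s)|\,ds .$$
In both the even and the odd case the left side is $\gg\beta n_k/\sqrt N$. The Cauchy–Schwarz inequality now yields (4.2).

The flux $\mathcal J=\operatorname{Im}(w'\bar w)$ satisfies $\mathcal J'=(\operatorname{Im}U)|w|^2$ and $\mathcal J(+\infty)=0$. For resonant $k$ we have $|\mathcal J(s_k)|\ll h^{9/10}n_k^2$. Since $-\arg t\asymp N^{-2}$, we have $(\operatorname{Im}U)'\gg hN^{-2}$ for $s\ge0$.

Suppose that $k<l\le\sqrt N$ are both resonant. Note that $s_l-s_k\ge2H$. If $\operatorname{Im}U(s_l)\ge0$, then (4.2) gives
$$-\mathcal J(s_l)\gg hN^{-2}\int_{s_l}^\infty(s-s_l)|w|^2\,ds\gg h^{1/2}N^{-3}n_l^2 .$$
If $\operatorname{Im}U(s_l)<0$, it gives
$$\mathcal J(s_k)-\mathcal J(s_l)\gg hN^{-2}\int_{s_k}^{s_l}(s_l-s)|w|^2\,ds\gg h^{1/2}N^{-3}(n_k^2+n_l^2).$$
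For large $A_1$, both estimates contradict the bound on the flux. ∎

### 4.3. The coupling to the lowest mode

**Proposition 4.3.** *Assume (4.1). If $P=a-Eb$ is not injective, then $\kappa(P)\ge\exp(-h^{-2})$.*

*Proof.* By Lemma 4.1 we have $\operatorname{Re}E\ge0$ and $|\operatorname{Im}E|\le1$. Expansion of (2.1) gives
$$P(u,w)=\sum_k\int(u_k'\bar w_k'+V_ku_k\bar w_k)\,d\eta+t\,\dot p(u,w)+O\big(Nh^2\|u\|_{H^1(\square)}\|w\|_{H^1(\square)}\big), \tag{4.3}$$
where
$$\dot p(u,w)=\iint_\square\Big(\xi(1-\eta)(u_\xi\bar w_\eta+u_\eta\bar w_\xi)+\frac{\xi^2}2(u_\xi\bar w_\xi-u_\eta\bar w_\eta-Eu\bar w)\Big).$$
Let $u\in\mathcal H$, and put
$$\sigma=\|Pu\|+|Lu|,\qquad\sigma'=\exp(h^{-3/2})\,\sigma,\qquad n=\|u\|_{H^1(\square)},\qquad\mathfrak e=h^{1/10}n+\sigma'.$$
We will show that $n\lesssim\mathfrak e$. We call $k>j$ *high* if $\pi^2k^2>|E|+1$, and *low* otherwise. Every low $k$ is at most $\sqrt N$.

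*High modes.* For these, $\operatorname{Re}V_k\ge\pi^2k^2/(N+1)$. Testing (4.3) with the sum $u_{\rm high}$ of the high modes of $u$ gives
$$\|u_{\rm high}\|\lesssim hn+\sigma. \tag{4.4}$$

*The equations for the other modes.* Let $k$ be low or equal to $j$. Testing (4.3) with $e_k\bar\varphi$ gives
$$\int(u_k'\varphi'+V_ku_k\varphi)=\int(f_k\varphi+g_k\varphi').$$
Here the $L^2$-norms of $f_k,g_k$ are $\lesssim hn+\sigma$ on $(0,1)$ and $\lesssim\sigma$ on $(1,\infty)$. So $\mathbf u_k=(u_k,u_k'-g_k)$ is absolutely continuous, and
$$\mathbf u_k'=\begin{pmatrix}0&1\\V_k&0\end{pmatrix}\mathbf u_k+\begin{pmatrix}g_k\\-f_k\end{pmatrix}. \tag{4.5}$$
The boundary condition reads $\mathbf u_k(0)=d_k\mathbf b$ for some $d_k\in\mathbb C$, where $\mathbf b=(1,0)$ in the even case and $\mathbf b=(0,1)$ in the odd case. Moreover, $\mathbf u_j(2)=(Lu,0)$.

We have $\operatorname{Re}V_k(0)\le\pi^2$ and $|\operatorname{Im}V_k(0)|\le1$, and $V_k=V_k(0)+O(hN)$ on $[0,2]$. Hence the transfer matrices of (4.5) on $[0,2]$ have norm $\lesssim1$. Let $c_k$ be the solution of $c''=(\pi^2k^2-E)c$ with Cauchy data $\mathbf b$ at $0$. Variation of constants gives
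$$|d_k|\lesssim n+\sigma,\qquad\|u_k-d_kc_k\|_{H^1(0,1)}\lesssim hn+\sigma,\qquad|d_j|\lesssim hn+\sigma. \tag{4.6}$$

*Non-resonant low modes.* For low $k$ we have $\operatorname{Re}V_k\ge1$ on $[N/h,\infty)$. There the Lax–Milgram lemma provides a solution of (4.5) whose $H^1$-norm and initial data are $\lesssim\sigma$. We continue it down to $\eta=0$. On $[1,N/h]$, Gronwall's inequality costs a factor $\exp(CN^2/h)\le h\exp(h^{-3/2})$. So the Cauchy data of this solution at $0$ are $\lesssim hn+h\sigma'$.

This solution differs from $\mathbf u_k$ by a multiple of $(\psi_k,\psi_k')$. Taking the determinant with that vector at $0$, we obtain $|d_k|\delta_k\lesssim hn+h\sigma'$. Hence $|d_k|\lesssim\mathfrak e$ unless $k$ is resonant.

*The resonant mode.* If no low mode is resonant, we have shown $n\lesssim\mathfrak e$. Otherwise, by Lemma 4.2, there is exactly one resonant low $k$, and
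$$\|u-d_ke_kc_k\|_{H^1(\square)}\lesssim\mathfrak e .$$
Let $\varphi$ solve $\varphi''=V_j\varphi$ on $[0,2]$ with Cauchy data $\mathbf b$. Then $\|\varphi-c_j\|_{H^1(0,1)}\lesssim h$. For $w=e_j\bar\varphi$, the sum in (4.3) equals $\varphi'(2)Lu$. Dividing (4.3) by $t$, we obtain
$$|d_k|\,|\dot p(e_kc_k,e_j\bar c_j)|\lesssim\mathfrak e. \tag{4.7}$$

The second factor plays the role of the Phillips–Sarnak integral, and it can be evaluated. The functions $f=e_kc_k$ and $g=e_jc_j$ are annihilated by $\partial_\xi^2+\partial_\eta^2+E$. Hence the vector field
$$\mathbf T=\big(f_\xi g_\eta+f_\eta g_\xi,\ \ f_\eta g_\eta-f_\xi g_\xi+Efg\big)$$
is divergence free. Its first component vanishes on $\xi=1$. Therefore
$$\dot p(f,\bar g)=\iint_\square\nabla\big(\tfrac12\xi^2(1-\eta)\big)\cdot\mathbf T=-\frac12\int_0^1\xi^2\,\mathbf T_2(\xi,0)\,d\xi .$$
Here $\mathbf T_2(\xi,0)$ equals $Ee_k(\xi)$ in the even case and $e_k(\xi)e_1(\xi)$ in the odd case. Thus
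$$|\dot p(f,\bar g)|=\frac{\sqrt2\,|E|}{\pi^2k^2}\quad\text{(even case)},\qquad|\dot p(f,\bar g)|=\frac{4k}{\pi^2(k^2-1)^2}\quad\text{(odd case)}.$$
Since $k$ is low, both quantities are $\gg N^{-3/2}$. So (4.7) gives $|d_k|\lesssim\mathfrak e$, and again $n\lesssim\mathfrak e$.

*Conclusion.* For large $A_1$ the term $h^{1/10}n$ can be absorbed. So $n$ and all $|d_k|$ are $\lesssim\sigma'$. We estimate the mode $j$ by (4.5) on $[0,2]$. We estimate the low modes by Gronwall's inequality up to $N/h$ and by coercivity beyond. Together with (4.4) this gives $\|u\|\lesssim\exp(2h^{-3/2})\,\sigma$, which implies the claim. ∎

### 4.4. Return to real triangles

**Proposition 4.4.** *We have*
$$\#\mathcal E(T,Q)+\int_3^Q\mathcal D(q,T)\,\frac{dq}q\le(TQ)^C .$$

*Proof.* We apply Proposition 3.1 to $a-Eb$, with $\mu$ as in Lemma 4.1 and
$$\tau=-A_1\log N+\frac{2\phi_0}\pi z,\qquad R=\frac N2,\qquad\varepsilon=\frac{\phi_0}{\pi A_1}.$$
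We choose $\ell$ such that $z=\ell$ corresponds to $q=Q$. Then $e^\ell\le(NQ)^C$ and $e^{\varepsilon\ell}\ll N^{1/2}Q$.

Lemma 4.1 gives (H1) with $B=(NQ)^C$, as well as (H2). Proposition 4.3 gives (H3) with $G=N^C$ on the segment where $\operatorname{Im}\tau=-N^{-2}$.

We have $R'\gg N^{1/2}/Q$, whereas the eigenvalues $\lambda_n\le3T$ for $q\le Q$ have $\mu\ll TQ^{2A}$. So they satisfy $\mu\le R'$ if $N$ is a suitable power of $TQ$. The change of norm alters $\log\kappa$ by $O(\log Q)$. Proposition 3.1 and Lemma 2.1 now give the claim. ∎

## 5. The small angles and a sublinear bound

Proposition 4.4 says nothing about integral $q$, since its bound exceeds $Q$. We improve it by using a much wider domain of complex parameters near $q=\infty$. In this section $R$ is large, $\mu=\lambda+1$ and $|\mu|<2R$.

### 5.1. Coordinates at the elliptic vertex

The formula
$$x+iy=\cos\theta-\sin\theta\,\cot\frac{\theta(X+iY)}2 \tag{5.1}$$
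defines conformal polar coordinates at the vertex $e^{i\theta}$. The two adjacent sides are $X=0$ and $X=1$. The distance $r$ to the vertex satisfies $\tanh(r/2)=e^{-\theta Y}$, and the metric is
$$W_\theta(Y)(dX^2+dY^2),\qquad W_\theta(Y)=\frac{\theta^2}{\sinh^2\theta Y}.$$
The right side of (5.1) is holomorphic at $\theta=0$, where it equals $1-2/(X+iY)$.

Fix a large absolute constant $Y_0$. For small $\theta$, the sector $\{0<X<1,\ Y>Y_0-1\}$ lies in a small neighborhood of the corner $(\xi,\eta)=(1,0)$. The radius $\rho$ of the sector $\{Y>Y_0\}$ is determined by
$$\theta=Y_0^{-1}\log\coth(\rho/2)=2Y_0^{-1}e^{-\rho}\big(1+O(e^{-2\operatorname{Re}\rho})\big). \tag{5.2}$$
We use (5.2) also for complex $\rho$ with large real part. Then $|\theta|<e^{-\operatorname{Re}\rho}$. For real $\rho$ we have $e^\rho\asymp q$, $\rho\le\log q$ and $d\rho\asymp dq/q$.

Let $\Sigma_\theta$ be the complement of the sector $\{Y>Y_0\}$ in the $(\xi,\eta)$-domain. On the collar $\{0\le X\le1,\ Y_0-1\le Y\le Y_0\}$, the change of coordinates $\Psi_\theta\colon(X,Y)\mapsto(\xi,\eta)$ is jointly real-analytic, including at $\theta=0$. It maps $X=0$ into $\xi=1$ and $X=1$ into $\eta=0$.

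Let $\chi(Y)$ be smooth, equal to $0$ near $Y_0-1$ and equal to $1$ near $Y_0$. For small real $\theta$, the map
$$\big((1-\chi)\Psi_0+\chi\Psi_\theta\big)\circ\Psi_0^{-1},$$
extended by the identity, is a diffeomorphism $\Sigma_0\to\Sigma_\theta$. It preserves the sides, and it preserves the coordinate $X$ on the arc $Y=Y_0$. We use it to pull $a$ and $t^2b$ back to $\Sigma_0$. The resulting forms are holomorphic in a disk around $\theta=0$. Their values at $(u,u)$ are $1+O(|\theta|)$ times those for $\theta=0$.

On the sector we expand $u=\sum_ku_k(Y)e_k(X)$. A mode $k\ge1$ contributes
$$\int\big(|u_k'|^2+(\pi^2k^2-\lambda W_\theta)|u_k|^2\big)dY \tag{5.3}$$
to the quadratic form $a-\lambda t^2b$. In the even case there is also the radial mode $u_0$. We substitute $r=\rho s$ and $u_0=e^{(\rho-r)/2}v(s)$. Then $v(1)=u_0(Y_0)$, and this mode contributes
$$\int_0^1\Big(\Big(\frac{v'}\rho-\frac v2\Big)\Big(\frac{\bar v'}\rho-\frac{\bar v}2\Big)-\lambda|v|^2\Big)\omega_\rho(s)\,ds,\qquad\omega_\rho(s)=\tfrac12\rho\,\theta e^\rho(1-e^{-2\rho s}). \tag{5.4}$$
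This expression is holomorphic in $\rho$.

### 5.2. The non-radial modes

The weight $W_\theta$ has poles for imaginary $\theta$. To pass them, we replace the part $Y>R$ of (5.3) by a boundary term.

**Lemma 5.1.** *The following holds uniformly in $k\ge1$.*

1. *There are functions $r_k(\lambda,\theta)=O(1/R)$, holomorphic for $|\lambda|<3R$, $0<|\theta|<R^{-2}$, $|\arg\theta|<4\pi/5$, with the following property. For $\theta>0$, the decaying solution of $\psi''=(\pi^2k^2-\lambda W_\theta)\psi$ satisfies $\psi'(R)=(r_k-\pi k)\psi(R)$.*
2. *Let $M\ge R^2$ be an integer, let $\Lambda=10M$, and let $\theta_1,\dots,\theta_M\in(0,1/\Lambda)$ be distinct. There are functions $\tilde r_k(\lambda,\theta)=O(1/R)$, holomorphic for $|\lambda|<3R$ and $|\theta|<1/\Lambda$, which agree with $r_k$ at each $\theta_i$ and satisfy $|\tilde r_k-r_k|\le e^{-\Lambda/2}$ for $0<\theta<1/\Lambda$.*

*Proof.* The substitution $\psi'/\psi=f-\pi k$ leads to the equation $f'=2\pi kf-f^2-\lambda W_\theta$. We solve it on the ray $R+\gamma[0,\infty)$, where $|\gamma|=1$ and $|\arg\gamma|\le\pi/3$, in the form
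$$f(Y)=\int_0^\infty e^{-2\pi k\gamma s}\,(f^2+\lambda W_\theta)(Y+\gamma s)\,\gamma\,ds. \tag{5.5}$$
The kernel has $L^1$-norm at most $1/\pi$. Suppose that $|W_\theta|\ll R^{-2}$ on the ray. Then the right side is a contraction of the unit ball for the supremum norm. Its fixed point is $O(1/R)$ and depends holomorphically on the parameters. We put $r_k=f(R)$.

The function $w/\sinh w$ is bounded within distance $1/10$ of the sector $|\arg w|\le7\pi/15$. So the choice $\gamma=e^{\mp i\pi/3}$ is admissible for $-\pi/10<\pm\arg\theta<4\pi/5$. For $\theta>0$, the same contraction acts on bounded holomorphic functions on $R+\{|\arg Y|\le\pi/3\}$ that are continuous up to the boundary. By Cauchy's theorem it does not depend on $\gamma$ there. Hence both definitions agree, for $\theta>0$, with the one for $\gamma=1$. They glue by the identity theorem, which proves part 1.

For part 2 take $\gamma=1$. Let $f^{(D)}$ be the fixed point of (5.5) with $W_\theta$ replaced by $W_\theta1_{Y\le D}$, and let $r^{(D)}=f^{(D)}(R)$. This is holomorphic and $O(1/R)$ for $|\operatorname{Im}\theta|<1/D$.

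Let $2R\le D<D'\le\infty$, and let $\theta$ be such that both fixed points are defined. By (5.5), the finite quantity
$$S=\sup_{Y\ge R}e^{2(D-Y)}|f^{(D')}(Y)-f^{(D)}(Y)|$$
satisfies $S\ll(S+1)/R$. Hence $S\le1$, and $|r^{(D')}-r^{(D)}|\le e^{-D}$.

On $(0,1/\Lambda)$ we write
$$g:=r_k-r^{(\Lambda)}=\sum_{i\ge0}\big(r^{(2^{i+1}\Lambda)}-r^{(2^i\Lambda)}\big).$$
Then $|g|\le e^{-\Lambda}$, and Cauchy's estimate gives
$$|\partial_\theta^lg|/l!\le\sum_{i\ge0}(2^{i+1}\Lambda)^le^{-2^i\Lambda}.$$
The same bound holds for the divided differences of $g$ of order $l$. By Newton's formula, the polynomial $p$ in $\theta$ of degree less than $M$ which interpolates $g$ at $\theta_1,\dots,\theta_M$ satisfies
$$|p|\le\sum_{i\ge0}\sum_{l<M}2^{(i+2)l}e^{-2^i\Lambda}\le e^{-3\Lambda/4}\qquad(|\theta|<1/\Lambda).$$
It depends holomorphically on $\lambda$. We take $\tilde r_k=r^{(\Lambda)}+p$. ∎

### 5.3. The reduced family

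Let $\mathcal K$ be the space of the following data, subject to the boundary conditions and to matching along $Y=Y_0$:

- a function on $\Sigma_0$, truncated in the cusp as in Section 2.3;
- a function $\sum_{k\ge1}u_k(Y)e_k(X)$ on the rectangle $Y_0<Y<R$;
- in the even case, a function $v$, regarded as a radial function on the unit disk.

We give $\mathcal K$ the Hilbert norm formed from the Euclidean $H^1$-norms, and we keep the functional $L$. This space does not depend on $\theta$.

The *reduced form* $P^{\rm red}$ on $\mathcal K$ is the sum of the form $a-\lambda t^2b$ on $\Sigma_0$, the integrals (5.3) over $(Y_0,R)$, the integral (5.4) in the even case, and the boundary term
$$\sum_{k\ge1}(\pi k-r_k)\,|u_k(R)|^2 .$$
We define $\tilde P^{\rm red}$ in the same way with $\tilde r_k$ in place of $r_k$.

In the even case the parameter is $\rho$, with $\operatorname{Re}\rho\ge2\log R$ and $|\arg\rho|\le c$. In the odd case it may also be $\theta$, with $|\theta|<R^{-2}$. The parameter is always restricted to the domain of $r_k$ or $\tilde r_k$, respectively.

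**Lemma 5.2.** *The families $P^{\rm red}$ and $\tilde P^{\rm red}$ are holomorphic and have the following properties. In the odd case all terms involving $\rho$ are to be omitted.*

1. *Their eigenvalues satisfy $|\arg\mu|\ll1/R+|\arg\rho|$.*
2. *They satisfy (H1) with $B=(R\sup|\rho|)^C$.*
3. *For $\theta=\pi/q>0$, the eigenvalues of $P^{\rm red}$ are the numbers $\lambda_n+1<2R$. The quantities $\kappa(P^{\rm red})$ and $\kappa_q(\lambda)$ agree up to a factor $B^C$.*

*Proof.* Write the form as $\mathfrak a-\mu\mathfrak b$, where $\mathfrak b$ collects the explicit coefficients of $-\lambda$ and the boundary term is included in $\mathfrak a$. Let $\mathfrak a_0,\mathfrak b_0$ be the positive forms obtained by setting $r_k=0$ and replacing the parameter by $|\rho|$ in the even case and by $\theta=0$ in the odd case. With $\alpha=1/R+|\arg\rho|$ we claim that
$$\mathfrak a(u,u)=(1+O(\alpha))\,\mathfrak a_0(u,u),\qquad\mathfrak b(u,u)=(1+O(\alpha))\,\mathfrak b_0(u,u). \tag{5.6}$$

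On $\Sigma_0$ this was noted in Section 5.1. On the rectangle we have $W_\theta=Y^{-2}(1+O(R^{-2}))$. For the boundary term it follows from Lemma 5.1. For (5.4), we use (5.2) and the boundedness of $w/(e^w-1)$ on $|\arg w|\le\pi/4$. These give $\omega_\rho=(1+O(\alpha))\omega_{|\rho|}$. Replacing $\rho$ by $|\rho|$ changes each of the two first-order factors in (5.4) by
$$O(\alpha)\Big(\Big|\frac{v'}{|\rho|}-\frac v2\Big|+|v|\Big).$$
This proves (5.6). Part 1 follows, since a null vector gives $\mu=\mathfrak a(u,u)/\mathfrak b(u,u)$.

We have $s\ll\omega_{|\rho|}(s)\ll|\rho|^2s$. With the trace inequality this shows that $\mathfrak a_0$ is equivalent to the squared norm of $\mathcal K$ up to a factor $O(|\rho|^C)$. We subdivide the disk, the rectangle and a long finite part of $\Sigma_0$ into small cells, and apply Poincaré's inequality as in Lemma 4.1. This gives a fixed subspace of codimension at most $(R\sup|\rho|)^C$ on which $\mathfrak b_0\le\mathfrak a_0/(10R)$. By (5.6), our forms are coercive on this subspace, and for $\mu=0$ they are coercive on all of $\mathcal K$. This proves part 2.

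For part 3 let $\mathcal H_1\subseteq\mathcal H$ consist of the functions $\sum_{k\ge1}u_k(Y)e_k(X)$ supported in $Y\ge R$. We use the inner product $a+t^2b$. Since $|\lambda W_\theta|\le3/R$ there, the form $a-\lambda t^2b$ is uniformly coercive on $\mathcal H_1$. Extension by $u_k(R)e^{-\pi k(Y-R)}$ shows that restriction identifies $\mathcal H_1^\perp$ with $\mathcal K$, with norms equivalent up to a factor $O(\rho^C)$.

The operator $J$ from Section 2.4 continues each mode $k\ge1$ beyond $R$ by the decaying solution. Integration by parts shows that the Schur complement is $P^{\rm red}$. Now Lemma 2.2 applies. ∎

### 5.4. The sublinear bound

**Proposition 5.3.** *We have*
$$\int_3^Q\mathcal D(q,T)\,\frac{dq}q\le T^CQ^{3/4}.$$

*Proof.* Let $\varepsilon>0$ be small, and let $R=C_\varepsilon TQ^\varepsilon$ with $C_\varepsilon$ large. In this proof, exponents denoted by $C$ do not depend on $\varepsilon$. Put
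$$\rho=3\log R+\tfrac32z .$$
Let $q_1\asymp R^3$ correspond to $z=1$. By Proposition 4.4, the range $q\le q_1$ contributes at most $R^C$. We may therefore assume that $q=Q$ corresponds to some $z=\ell\ge1$. Then $e^\ell\le Q^{2/3}$.

On $\Omega$ we have $|\operatorname{Im}\rho|<3\pi/4$, so $|\arg\theta|<4\pi/5$ by (5.2). Thus $P^{\rm red}$ is defined there. Moreover, $|\arg\rho|\ll1/\log R$. So Lemma 5.2 gives (H2), and (H1) with $B=(R\log Q)^C$.

By Proposition 4.4 and Markov's inequality, $\mathcal D(q,2R)\le R^C$ on at least half of the segment $0\le z\le1$. This gives (H3) with $G=B^C$. For large $C_\varepsilon$ we have $R'\ge3T+1$. Proposition 3.1 and Lemmas 2.1 and 5.2 now bound the integral by
$$Q^{2/3}(R\log Q)^C .$$
It remains to fix $\varepsilon$ with $C\varepsilon<1/12$. ∎

## 6. Exceptional Hecke triangle groups

**Theorem 6.1.** *There is an absolute constant $C$ such that for all $T\ge2$ and $Q\ge3$,*
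$$\#\mathcal E^+(T,Q)\le(T\log Q)^C,\qquad\#\mathcal E^-(T,Q)\le T^C .$$

*Proof.* We start with the even case. We choose large absolute constants $K$, $C_1$, $C_2$, in this order, and put
$$R=C_1T(\log Q)^K,\qquad M=\lceil R^{C_2}\rceil,\qquad\Lambda=10M,\qquad\rho=\tfrac{11}{10}(\log\Lambda)\,e^{z/K}.$$
In what follows, exponents denoted by $C$ do not depend on $C_2$.

The parameter $q_1$ corresponding to $z=1$ satisfies $q_1\ll\Lambda^{6/5}$. By Proposition 4.4, the number of $T$-exceptional $q\le q_1$ is bounded by a fixed power of $R$. So it suffices to show that there are fewer than $M$ of them in $(q_1,Q]$.

Suppose that there are $M$ of them. We take their angles as the nodes $\theta_i$ in Lemma 5.1 and consider $\tilde P^{\rm red}$. At each node it coincides with $P^{\rm red}$. So at each node we have $\kappa(\tilde P^{\rm red})=0$ for some $\mu\in[1,T+1]$.

Let $z=\ell$ correspond to $q=Q$. Then $\ell\ge1$ and $e^\ell\le(\log Q)^K$. On $\Omega$ we have
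$$\operatorname{Re}\rho\ge\log\Lambda,\qquad|\rho|\le2\log Q,\qquad|\arg\rho|\le\frac\pi{2K}.$$
In particular $|\theta|<1/\Lambda$, so $\tilde P^{\rm red}$ is defined on all of $\Omega$. By Lemma 5.2 it satisfies (H1) with $B=R^C$, and (H2) with $\varepsilon=\frac12$. For large $C_1$ we have $R'\ge T+1$.

On the segment $0\le z\le1$ we have $q\ll\Lambda^{6/5}$ and $dz\ll dq/q$. We apply Proposition 5.3 with $2R$ in place of $T$, Markov's inequality, and Lemma 5.2. They show that on at least half of this segment,
$$\kappa(P^{\rm red})\ge2e^{-G}\quad\text{for all }|\mu|\le R,\qquad\text{where }G=R^C\Lambda^{9/10}.$$
For large $C_2$ we have $G\le\Lambda/4$. For real parameters, $\|\tilde P^{\rm red}-P^{\rm red}\|\ll e^{-\Lambda/2}$. Hence $\tilde P^{\rm red}$ satisfies (H3) with this $G$. Proposition 3.1 now gives
$$M\ll e^\ell B^3G\le R^CM^{9/10}.$$
This is false for large $C_2$, which proves the first bound.

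In the odd case we put $R=C_1T$ and define $M$ and $\Lambda$ as before. Proposition 4.4 bounds the number of $T$-exceptional $q\le2\pi\Lambda$ by a fixed power of $T$. Suppose that there are $M$ larger ones, and take their angles as nodes. As there is no radial mode, we can use
$$\theta=\frac{2-z}{4\Lambda},\qquad\ell=1 .$$
Then $|\theta|<1/\Lambda$ on $\Omega$, and all nodes lie in $0\le z\le2$. On $0\le z\le1$ we have $q\asymp\Lambda$ and $dz\asymp dq/q$. Exactly as above, (H1)–(H3) hold with $B=R^C$, $\varepsilon=\frac12$ and $G=R^C\Lambda^{3/4}$. We obtain $M\le R^CM^{3/4}$, which is again false for large $C_2$. ∎

**Corollary 6.2.**

1. *For each $\epsilon>0$ there is $\delta>0$ such that the following holds for all but $O_\epsilon(Q^\epsilon)$ integers $q\in[3,Q]$. Every Maass cusp form for $\Gamma_q$ with eigenvalue at most $q^\delta$ is odd, has a non-zero first Fourier coefficient, and spans its eigenspace.*
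2. *For each $T$, the odd spectrum of $\Gamma_q$ in $[0,T]$ is simple for all but finitely many $q$.*

*Proof.* For part 1 apply Theorem 6.1 with $T=2Q^\delta$ and $\delta=\epsilon/(2C)$. Part 2 holds because the second bound does not depend on $Q$. ∎

Let $N_q(T)$ count the Maass cusp forms for $\Gamma_q$ with eigenvalue at most $T$. The main term in Weyl's law for $\Gamma_q\backslash\mathbb H$ is $(1-2/q)T/4$. In our range the cusp forms supply only half of it.

**Corollary 6.3.** *Let $q\to\infty$ through the integers which satisfy the conclusion of Corollary 6.2(1), and let $T\to\infty$ with $T\le q^\delta$. Then $N_q(T)\sim T/8$.*

*Proof.* For these $q$ and $T$, the number $N_q(T)$ is the Dirichlet counting function of $\mathcal T_q$. For $q\ge q_0$ we have $\mathcal T_{q_0}\subseteq\mathcal T_q\subseteq\mathcal T_\infty$, where $\mathcal T_\infty$ is the triangle with $t=1$. The Dirichlet counting functions of the two fixed triangles obey Weyl's law [Ve]. They are therefore asymptotic to $(1-2/q_0)T/8$ and to $T/8$. We use domain monotonicity and let $q_0\to\infty$. ∎

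## 7. Period functions and billiard flows

We return to the dynamical formulation of the conjecture in [Po2, Section 7]. Let $\operatorname{Re}s=\frac12$ and $s\ne\frac12$. We use three known results.

- The even period functions for $\Gamma_q$, that is, the sufficiently regular even $1$-eigenfunctions of the slow transfer operator with parameter $s$, form a space isomorphic to the space of even cusp forms with eigenvalue $s(1-s)$ [MP].
- The fast transfer operator $\mathcal L_s^+$ of the billiard flow with Neumann weights has the eigenvalue $1$ if and only if such a cusp form exists [Po1].
- The order of vanishing of the Selberg zeta function at $s$ is the dimension of the space of all cusp forms with this eigenvalue [Ve].

Together with Corollary 6.2 they yield the following.

**Corollary 7.1.** *For each $\epsilon>0$ there is $\delta>0$ such that the following holds for all but $O_\epsilon(Q^\epsilon)$ integers $q\in[3,Q]$. If $\operatorname{Re}s=\frac12$, $s\ne\frac12$ and $|s|^2\le q^\delta$, then $\Gamma_q$ has no non-zero even period function with parameter $s$, the Fredholm determinant $\det(1-\mathcal L_s^+)$ does not vanish, and the Selberg zeta function of $\Gamma_q$ has at most a simple zero at $s$.*

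Our method counts the exceptional real parameters but does not locate them. Excluding all even cusp forms for a given group, such as $\Gamma_5$, appears to require an argument which distinguishes integral from non-integral $q$.

## References

[CV] Y. Colin de Verdière, *Pseudo-laplaciens II*, Ann. Inst. Fourier 33 (1983), 87–113.

[He] D. Hejhal, *On eigenvalues of the Laplacian for Hecke triangle groups*, Adv. Stud. Pure Math. 21 (1992), 359–408.

[HJ] L. Hillairet and C. Judge, *Hyperbolic triangles without embedded eigenvalues*, Ann. of Math. 187 (2018), 301–377; arXiv:1402.4533.

[Hi] E. Hille, *Ordinary differential equations in the complex domain*, Wiley, 1976.

[Ju] C. Judge, *On the existence of Maass cusp forms on hyperbolic surfaces with cone points*, J. Amer. Math. Soc. 8 (1995), 715–759.

[LP] P. Lax and R. Phillips, *Scattering theory for automorphic functions*, Princeton University Press, 1976.

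[Lu] W. Luo, *Nonvanishing of $L$-values and the Weyl law*, Ann. of Math. 154 (2001), 477–502.

[MP] M. Möller and A. Pohl, *Period functions for Hecke triangle groups, and the Selberg zeta function as a Fredholm determinant*, Ergodic Theory Dynam. Systems 33 (2013), 247–283; arXiv:1103.5235.

[PS1] R. Phillips and P. Sarnak, *On cusp forms for co-finite subgroups of $PSL(2,\mathbb R)$*, Invent. Math. 80 (1985), 339–364.

[PS2] R. Phillips and P. Sarnak, *Automorphic spectrum and Fermi's golden rule*, J. Anal. Math. 59 (1992), 179–187.

[Po1] A. Pohl, *Odd and even Maass cusp forms for Hecke triangle groups, and the billiard flow*, Ergodic Theory Dynam. Systems 36 (2016), 142–172; arXiv:1303.0528.

[Po2] A. Pohl, *Symbolic dynamics, automorphic functions, and Selberg zeta functions with unitary representations*, arXiv:1503.00525.

[Ve] A. Venkov, *Spectral theory of automorphic functions*, Proc. Steklov Inst. Math. 153 (1982).

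[Wi] A. Winkler, *Cusp forms and Hecke groups*, J. Reine Angew. Math. 386 (1988), 187–204.

[Wo] S. Wolpert, *Disappearance of cusp forms in special families*, Ann. of Math. 139 (1994), 239–291.
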